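\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{{\rm i}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{\sc Pointwise homogenisation on arbitrary periodic singular structures and the quenched Kipnis--Varadhan theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study divergence-form elliptic equations, including the polarised Maxwell system, on the $\eps$-contraction of a periodic Borel measure $\mu.$ We prove that homogenisation takes place at $\mu$-almost every point of the structure, uniformly over Lipschitz right-hand sides. The measure is arbitrary: no Poincar\'e inequality is assumed, and the coefficients need not be symmetric. The result follows from a new maximal inequality, valid for every stationary Markov chain that satisfies the sector condition. The same inequality shows that the invariance principle of Kipnis and Varadhan holds from almost every starting point, which answers their question of 1986. It also gives the quenched invariance principle for ergodic random conductances under a first moment condition, in all dimensions. The main tools are a corrector whose regularising term is weighted by the energy density, and a summation estimate across scales that replaces the spectral theorem.
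\end{abstract}

\section{Introduction}

Periodic Borel measures provide one language for perforated media, networks, junctions of plates and degenerate weights. Homogenisation in this setting was developed by Zhikov \cite{Zh} and by Bouchitt\'e and Fragal\`a \cite{BF}; see \cite{ZPi} for random measures. For scalar equations, convergence of solutions in the mean requires only that the measure be ergodic.

Stronger conclusions have so far required more of the measure. Cherednichenko and D'Onofrio asked how much of the operator-norm theory of Birman and Suslina \cite{BS} survives for arbitrary periodic measures. They treated the scalar equation in \cite{CD1} and the Maxwell system in \cite{CD2,CD3}, each time under a Poincar\'e-type inequality on the period cell. The abstract schemes of \cite{CW,CKS} rest on gap conditions of a similar kind. For the $L^2$ operator norm some such hypothesis is unavoidable, see Remark \ref{traps}. We show that in the scalar case another strengthening of mean convergence needs no hypothesis at all: homogenisation holds at almost every individual point.

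In probabilistic terms, this is the passage from an averaged central limit theorem to a ``quenched'' one, in which the starting point is fixed. Kipnis and Varadhan \cite{KV} proved the averaged invariance principle for additive functionals of reversible Markov processes with finite asymptotic variance, and asked whether it holds from almost every starting point. Their theorem was applied to random media in \cite{DFGW}, and Varadhan \cite{V} extended it to non-reversible processes under the sector condition. Quenched versions are known under additional spectral assumptions \cite{DL,CP}; the one in \cite{CP} exceeds the condition of \cite{KV} by a squared iterated logarithm.

The same obstacle appears for random walks among stationary ergodic conductances $\omega$ on $\Z^d.$ Suppose that $\omega\in L^p$ and $\omega^{-1}\in L^q.$ The quenched invariance principle was proved for $1/p+1/q<2/d$ in \cite{ADS}, and for $1/p+1/q<2/(d-1)$ in \cite{BeS}. The expected condition $p=q=1$ was known to suffice for $d\le2,$ see \cite{Bi}, and moments of order less than one do not suffice \cite{BBT}. For periodic measures the closest result is due to Ba and Mathieu \cite{BM}, who treat $d\mu=\varrho\,dx$ with $\varrho$ and $\varrho^{-1}$ locally integrable. These proofs use Sobolev inequalities or low dimension. To the best of our knowledge, the question of \cite{KV} and the case $p=q=1,$ $d\ge3,$ have remained open. Both are settled below.

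We now describe the problem. Let $Q=[0,1)^d,$ and let $\mu$ be any $\Z^d$-periodic Borel measure with $\mu(Q)=1.$ Put $\mu^\eps(B)=\eps^d\mu(\eps^{-1}B).$ Let $A$ be a real periodic Borel matrix function, not necessarily symmetric, such that for some $c_A\ge1$
\begin{equation}\label{ell}
A\theta\cdot\theta\ge c_A^{-1}|\theta|^2,\qquad |A\theta|\le c_A|\theta|\qquad\forall\theta\in\R^d.
\end{equation}
For a compactly supported Lipschitz function $f$ we consider the equation
\begin{equation}\label{eq}
-\divv\bigl(A(\cdot/\eps)\nabla u^\eps\bigr)+u^\eps=f,
\end{equation}
understood with respect to $\mu^\eps.$ Let $u_{\rm hom}$ solve the homogenised equation. We shall prove that there is one periodic set $S$ of full measure such that, for all $f$ and $\eps\in(0,1),$
\begin{equation}\label{goal}
\bigl|u^\eps(\eps y)-u_{\rm hom}(\eps y)\bigr|\le r(\eps,y)\,\|\nabla f\|_{L^\infty},\qquad \lim_{\eps\to0}r(\eps,y)=0\qquad\forall y\in S,
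\end{equation}
where $r$ is periodic in $y$ and does not depend on $f.$ After the removal of a fixed, arbitrarily small periodic part of the structure, the resolvents therefore converge in the norm of operators from Lipschitz functions to $L^\infty.$

The proof has two new ingredients. The first is a regularised cell problem in which the zero-order term is weighted by the energy density. With this weight, the corrector can be estimated against the occupation measure of the process started from an arbitrary set. The second is a bound on the sum of the $p$-th powers of the normalised correctors over all dyadic scales. In the symmetric case it holds with $p=2,$ by the spectral theorem. For general sectorial forms quadratic estimates of this type fail \cite{Mc}, and we use the maximum principle to obtain a large finite $p.$ Two classical devices enter the argument. One is the iteration by which Gurarii and Gurarii \cite{GG} and James \cite{J} estimate basic sequences in uniformly convex spaces. The other is the use of small powers of a positive function as test functions, as in \cite{St}.

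Sections \ref{sob} and \ref{floq} express the solution of \eqref{eq} through a Markov chain on the period cell. Section \ref{helm} isolates the two properties of this chain that we need. The main results, Theorems \ref{max}--\ref{pde}, are stated in Section \ref{asym}, where the last two are deduced from the first. Theorem \ref{max} is proved in Section \ref{proof}. Section \ref{appl} contains the applications to the Maxwell system, additive functionals and random conductances.

\section{Sobolev spaces and the Green kernel}\label{sob}

We follow \cite{Zh}. The dot product of complex vectors is sesquilinear, and $C^\infty_\#$ is the set of smooth periodic functions. Functions on $Q$ are extended periodically.

\begin{defi}
The space $H^1(\R^d,d\mu)$ is the closure of $\{(\varphi,\nabla\varphi):\varphi\in C_0^\infty(\R^d)\}$ in $L^2(\R^d,d\mu)^{1+d}.$ The space $H^1_\#$ is the closure of $\{(\varphi,\nabla\varphi):\varphi\in C^\infty_\#\}$ in $L^2(Q,d\mu)^{1+d}.$ The measure $\mu$ is ergodic if $(u,0)\in H^1_\#$ implies that $u$ is constant.
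\end{defi}

For $f\in L^2(\R^d,d\mu),$ the Lax--Milgram theorem gives a unique pair $(u,v)\in H^1(\R^d,d\mu)$ with
\begin{equation}\label{weak}
\int_{\R^d}\bigl(Av\cdot\psi+u\overline\varphi\bigr)d\mu=\int_{\R^d}f\overline\varphi\,d\mu\qquad\forall(\varphi,\psi)\in H^1(\R^d,d\mu).
\end{equation}
We write $u=Rf$ and note that $\|R\|\le1.$ Equation \eqref{eq} is understood in the same way, with $\mu^\eps$ and $A(\cdot/\eps)$ in place of $\mu$ and $A.$

Let $L^2_{\rm pot}$ be the closure of $\{\nabla\varphi:\varphi\in C^\infty_\#\}$ in $L^2(Q,d\mu)^d.$ For $\theta\in\R^d,$ let $v_\theta$ be the unique element of $L^2_{\rm pot}$ for which $A(\theta+v_\theta)$ is orthogonal to $L^2_{\rm pot}.$ The homogenised matrix is defined by
\begin{equation}\label{Ahom}
A^{\rm hom}\theta=\int_QA(\theta+v_\theta)\,d\mu.
\end{equation}

\begin{prop}\label{kernel}
There is a Borel sub-probability kernel $R(y,dz)$ such that $Rf(y)=\int f(z)R(y,dz)$ for $\mu$-almost all $y.$ It satisfies $R(y+n,B+n)=R(y,B)$ for $n\in\Z^d,$ and $\int R(y,B)\,d\mu(y)\le\mu(B).$
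\end{prop}

\begin{proof}
Let $0\le f\le1.$ Take a smooth non-decreasing function $\Phi$ with bounded derivative, vanishing exactly on $[0,1].$ By approximation, $(\Phi(u),\Phi'(u)v)\in H^1(\R^d,d\mu).$ Using this pair in \eqref{weak} gives $\int(u-f)\Phi(u)\,d\mu\le0,$ so $0\le u\le1.$ The same holds for $R^*,$ which corresponds to $A^\top.$

The positive bilinear form $\int gRf\,d\mu$ on continuous compactly supported functions is therefore represented by a Radon measure on $\R^d\times\R^d$ with both marginals bounded by $\mu.$ This measure is invariant under diagonal shifts by $\Z^d.$ We disintegrate it over $y\in Q$ and extend the kernel by periodicity.
\end{proof}

\section{Floquet transform}\label{floq}

For $\kappa\in Q'=[-\pi,\pi)^d,$ $\lambda>0$ and $g\in L^2(Q,d\mu),$ the fibre problem is to find $(u,v)\in H^1_\#$ such that
\begin{equation}\label{fibre}
\int_QA(v+\ii\kappa u)\cdot(\psi+\ii\kappa\varphi)\,d\mu+\lambda\int_Qu\overline\varphi\,d\mu=\lambda\int_Qg\overline\varphi\,d\mu\qquad\forall(\varphi,\psi)\in H^1_\#.
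\end{equation}
It has a unique solution, which depends continuously on $\kappa$ and $g.$

\begin{prop}\label{fibreprop}
For $\lambda=1$ and all $\kappa\in Q',$ the first component of the solution to \eqref{fibre} is
\[
P_\kappa g(y):=\int_{\R^d}e^{\ii\kappa\cdot(z-y)}g(z)\,R(y,dz).
\]
\end{prop}

\begin{proof}
By Proposition \ref{kernel}, the operators $P_\kappa$ are contractions in $L^2(Q,d\mu),$ strongly continuous in $\kappa.$ The transform $\widehat f(\kappa,y)=\sum_nf(y+n)e^{-\ii\kappa\cdot(y+n)}$ is, up to a constant factor, unitary from $L^2(\R^d,d\mu)$ to $L^2(Q'\times Q,d\kappa\times d\mu),$ by Parseval's identity ({\it cf.} \cite{CD1}).

Let $f\in C_0^\infty(\R^d),$ and let $(u,v)$ solve \eqref{weak}. By approximation, $(\widehat u,\widehat v-\ii\kappa\widehat u)\in H^1_\#$ for almost all $\kappa.$ Test \eqref{weak} with all lattice translates of $\varphi\in C_0^\infty(\R^d).$ Uniqueness of Fourier coefficients shows that, for almost all $\kappa,$ this pair satisfies \eqref{fibre} with $g=\widehat f(\kappa,\cdot)$ and the test function $\widehat\varphi(\kappa,\cdot).$ The exceptional set can be made independent of $\varphi$ by using a countable dense family. For each $\kappa$ the functions $\widehat\varphi(\kappa,\cdot)$ exhaust $C^\infty_\#,$ so the pair solves \eqref{fibre}.

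On the other hand, periodicity of the kernel gives $\widehat u(\kappa,\cdot)=P_\kappa\widehat f(\kappa,\cdot).$ The claim follows for $g=\widehat f(\kappa,\cdot)$ and almost all $\kappa,$ then for all $\kappa$ by continuity, and for all $g$ by density.
\end{proof}

In particular $P_01=1.$ After a change on a periodic null set, we may assume that every $R(y,\cdot)$ is a probability measure. Let $Y_n$ be the Markov chain on $\R^d$ with kernel $R,$ and set
\begin{equation}\label{chain}
\xi_n=Y_n\ {\rm mod}\ \Z^d,\qquad Z_n=Y_n-Y_{n-1},\qquad X_n=Z_1+\dots+Z_n.
\end{equation}
The chain $\xi_n$ has transition operator $P_0.$ It preserves $\mu|_Q,$ as one sees by taking $\varphi=1$ in \eqref{fibre}.

After rescaling, \eqref{eq} reads $u=R(\eps^2f(\eps\,\cdot)+(1-\eps^2)u)$ for $u=u^\eps(\eps\,\cdot).$ Summing the Neumann series, we obtain
\begin{equation}\label{rep}
u^\eps(\eps y)=\E_yf(\eps y+\eps X_T),\qquad \PP(T=n)=\eps^2(1-\eps^2)^{n-1},\quad n\ge1,
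\end{equation}
where $\E_y$ refers to $Y_0=y$ and $T$ is independent of the chain. We always use the representative \eqref{rep} of $u^\eps.$ It is continuous in $\eps$ for fixed $y,$ and any other representative with this property agrees with it outside a single null set of $y.$

\section{Helmholtz decomposition for a Markov chain}\label{helm}

We now pass to a general setting, in which functions are real-valued. Let $\Xi$ be a standard Borel space. Consider a sequence $\xi_0,(Z_1,\xi_1),(Z_2,\xi_2),\dots$ with $\xi_n\in\Xi$ and $Z_n\in\R^d,$ such that the law of $(Z_n,\xi_n)$ given the past is a fixed kernel evaluated at $\xi_{n-1}.$ Put $X_n=Z_1+\dots+Z_n.$ Let $P$ be the transition operator of $\xi_n,$ and let $m$ be an invariant probability measure.

We write $\PP_x,\E_x$ when $\xi_0=x,$ and $\PP,\E$ when $\xi_0$ has law $m.$ Integrals over $\Xi$ and the inner product $\langle\cdot,\cdot\rangle$ refer to $m.$ Set
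\[
L=P-I,\qquad\delta g=g(\xi_1)-g(\xi_0),\qquad\cE(f,g)=\langle-Lf,g\rangle,\qquad\cE(g)=\cE(g,g)=\tfrac12\E(\delta g)^2.
\]
The chain is ergodic if $\cE(g)=0$ only for constant $g.$ For $b\in L^2(m),$ let $\|b\|_{-1}\in[0,\infty]$ be the least constant such that $|\langle b,g\rangle|\le\|b\|_{-1}\cE(g)^{1/2}$ for all $g\in L^2(m).$

\begin{assumption}\label{ass}
{\rm(a)} The sector condition holds: for some $K\ge1,$
\[
|\cE(f,g)|\le K\cE(f)^{1/2}\cE(g)^{1/2}\qquad\forall f,g\in L^2(m).
\]
{\rm(b)} One has $\E|Z_1|^2<\infty,$ and each component $b$ of the drift $x\mapsto\E_xZ_1$ satisfies $\|b\|_{-1}<\infty.$
\end{assumption}

Every reversible chain satisfies (a) with $K=1.$ For the problem \eqref{eq}, the assumption places no restriction on the measure.

\begin{prop}\label{verify}
For every periodic $\mu,$ the chain \eqref{chain} satisfies Assumption \ref{ass}. It is ergodic if $\mu$ is ergodic.
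\end{prop}

\begin{proof}
Let $(u,v)$ and $(u',v')$ solve \eqref{fibre} with $\kappa=0,$ $\lambda=1$ and data $g,$ $g'.$ Writing $g'=u'+(g'-u')$ gives
\begin{equation}\label{yos}
\cE(g,g')=\langle g-u,g'\rangle=\int_QAv\cdot v'\,d\mu+\langle g-u,g'-u'\rangle.
\end{equation}
Hence (a) holds with $K=c_A^2.$ If $\cE(g)=0,$ then $(g,0)=(u,v)\in H^1_\#,$ which proves the last claim.

Write the solution of \eqref{fibre} with $\lambda=1,$ $g=1$ as $(1+z_\kappa,v_\kappa).$ The pair $(z_\kappa,v_\kappa)$ solves the same problem with right-hand side $-\ii\int_QA\kappa\cdot(\psi+\ii\kappa\varphi)\,d\mu,$ so its norm is $O(|\kappa|).$ Taking $\varphi=1$ then gives
\[
\E(1-\cos\kappa\cdot Z_1)=-{\rm Re}\int_Qz_\kappa\,d\mu=O(|\kappa|^2).
\]
By Fatou's lemma, $\E|Z_1|^2<\infty.$

Fix $\theta\in\R^d$ and put $b(x)=\E_x[\theta\cdot Z_1].$ As $t\to0,$ the pair $(z_{t\theta},v_{t\theta})/(\ii t)$ converges to a pair $(b,\zeta)$ satisfying
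\[
\langle b,\varphi\rangle=-\int_QA(\theta+\zeta)\cdot\psi\,d\mu\qquad\text{for all real }(\varphi,\psi)\in H^1_\#.
\]
Thus $\langle b,g\rangle=\langle b,g-u\rangle-\int_QA(\theta+\zeta)\cdot v\,d\mu.$ By \eqref{yos}, this is bounded by a multiple of $\cE(g)^{1/2}.$
\end{proof}

Let $\mathcal V$ be the closure of $\{\delta g:g\in L^2(m)\}$ in $L^2(\PP).$ Its elements are functions of $(\xi_0,\xi_1)$ and play the part of potential fields. The next statement is the standard construction of the corrector \cite{KV,V}.

\begin{prop}\label{dec}
Let Assumption \ref{ass}{\rm(a)} hold, and let $\|b\|_{-1}<\infty.$ There are $G\in\mathcal V$ and bounded functions $g_l$ such that
\[
\delta g_l\to G\ \text{ in }L^2(\PP),\qquad\|b+Lg_l\|_{-1}\to0,\qquad\E_xG=-b(x)\ \text{ for almost all }x.
\]
\end{prop}

\begin{proof}
By the sector condition, $(\delta f,\delta g)\mapsto\cE(f,g)$ extends to a bounded coercive form $\widetilde\cE$ on $\mathcal V.$ The Lax--Milgram theorem gives $G$ with $\widetilde\cE(G,\delta g)=\langle b,g\rangle$ for all $g.$ Choose bounded $g_l$ with $\delta g_l\to G.$ Then $\langle b+Lg_l,g\rangle=\widetilde\cE(G-\delta g_l,\delta g),$ which proves the second claim. Since $\cE(g)\le2\|g\|^2,$ we also have $\E_x\delta g_l=Lg_l(x)\to-b(x)$ in $L^2(m).$
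\end{proof}

Applying this to each component of the drift, we obtain $G\in\mathcal V^d$ such that
\begin{equation}\label{mart}
M_n=D_1+\dots+D_n,\qquad D_k=Z_k+G(\xi_{k-1},\xi_k),
\end{equation}
is a square-integrable martingale under $\PP_x$ for almost all $x.$

\section{Asymptotic approximation at almost every point}\label{asym}

For $b\in L^2(m),$ define
\[
S_k(b)=\sum_{i=0}^{k-1}b(\xi_i),\qquad\mathcal Mb(x)=\sup_{n\ge1}\frac1{\sqrt n}\,\E_x\max_{k\le n}|S_k(b)|.
\]
Our principal estimate is the following.

\begin{thm}\label{max}
Under Assumption \ref{ass}{\rm(a)}, there is $C>0,$ depending only on $K,$ such that
\[
m\{\mathcal Mb>t\}\le Ct^{-2}\|b\|_{-1}^2\qquad\forall t>0,\quad b\in L^2(m).
\]
\end{thm}

We postpone its proof and derive two consequences. For $0\le\phi\in L^1(m),$ put $\phi^*=\sup_nn^{-1}\sum_{k<n}P^k\phi.$ Hopf's maximal inequality \cite{Kr} states that
\begin{equation}\label{hopf}
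m\{\phi^*>t\}\le t^{-1}\int\phi.
\end{equation}

\begin{thm}\label{qip}
Under Assumption \ref{ass}, for $m$-almost every $x$ one has
\begin{equation}\label{approx}
\lim_{n\to\infty}\frac1{\sqrt n}\,\E_x\max_{k\le n}|X_k-M_k|=0,
\end{equation}
and the processes $t\mapsto n^{-1/2}X_{\lfloor nt\rfloor}$ converge in law under $\PP_x,$ in the Skorokhod space, to a Brownian motion with a covariance matrix $\Sigma(x).$ If the chain is ergodic, then $\Sigma=\E[D_1D_1^\top].$
\end{thm}

\begin{proof}
It suffices to prove \eqref{approx} for one component. Take $g_l$ from Proposition \ref{dec}, and set $b_l=b+Lg_l$ and $\phi_l(x)=\E_x(G-\delta g_l)^2.$ Since $\E_x(G-\delta g_l)=-b_l(x),$ we can write
\[
M_k-X_k=g_l(\xi_k)-g_l(\xi_0)-S_k(b_l)+N_k,
\]
where $N_k$ is a martingale with $\E_xN_n^2\le n\phi_l^*(x).$ By Doob's inequality, the upper limit of the expression in \eqref{approx} is at most $\mathcal Mb_l(x)+2\phi_l^*(x)^{1/2},$ for every $l.$ This bound tends to zero in measure as $l\to\infty,$ by Theorem \ref{max} and \eqref{hopf}. Hence \eqref{approx} holds.

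The rest is the usual martingale argument, {\it cf.} \cite{DL}. For $\phi\in L^1(m),$ the ergodic theorem for stationary Markov chains gives $n^{-1}\sum_{k<n}\phi(\xi_k)\to\Pi\phi(x),$ $\PP_x$-almost surely for almost all $x.$ Here $\Pi$ is the conditional expectation with respect to the $P$-invariant sets. The choice $\phi(x)=\E_x[D_1D_1^\top]$ shows that the averaged conditional covariances of the $D_k$ converge to $\Sigma(x):=\Pi\phi(x).$ The choices $\phi(x)=\E_x[|D_1|^2;|D_1|>l],$ with $l\to\infty,$ give the conditional Lindeberg condition. These two properties imply the invariance principle for $M_n$ under $\PP_x,$ see \cite{He}, and \eqref{approx} transfers it to $X_n.$
\end{proof}

\begin{thm}\label{pde}
Let $\mu$ be any periodic Borel measure with $\mu(Q)=1,$ and let $A$ satisfy \eqref{ell}. There are a periodic set $S$ of full measure and a periodic symmetric non-negative matrix function $a$ such that \eqref{goal} holds, where for each $y\in S$ the function $u_{\rm hom}$ solves the constant-coefficient equation
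\[
-\divv_x\bigl(a(y)\nabla_xu_{\rm hom}\bigr)+u_{\rm hom}=f\qquad\text{in }L^2(\R^d,dx).
\]
If $\mu$ is ergodic, then $a$ is the symmetric part of the matrix \eqref{Ahom}. For every $\eta>0$ there is a periodic set $S_\eta\subset S$ with $\mu(Q\setminus S_\eta)<\eta$ on which $r(\eps,\cdot)\to0$ uniformly.
\end{thm}

\begin{proof}
Theorem \ref{qip} applies to the chain \eqref{chain}, by Proposition \ref{verify}. Let $\mathcal N_y$ be a centred Gaussian vector with covariance $\Sigma(y).$ Denote by $W$ the Kantorovich distance between laws, that is, the supremum of the difference of expectations over $1$-Lipschitz functions.

For almost all $y,$ the sequence $M_n/\sqrt n$ is bounded in $L^2(\PP_y),$ by \eqref{hopf}. In view of \eqref{approx}, the sequence $X_n/\sqrt n$ is uniformly integrable under $\PP_y.$ It converges in law to $\mathcal N_y,$ and so
\[
d_n(y):=W(X_n/\sqrt n,\mathcal N_y)\to0.
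\]
Let $S$ be the set where all $d_n$ are finite and $d_n\to0.$ It is periodic, since the law of $X_n$ depends only on $y$ modulo $\Z^d.$

Let $T_0$ be an independent exponential variable of mean one, and put $a=\Sigma/2.$ The vector $\sqrt{T_0}\,\mathcal N_y$ has characteristic function $(1+a(y)\theta\cdot\theta)^{-1},$ so $u_{\rm hom}(x)$ is the expectation of $f(x+\sqrt{T_0}\,\mathcal N_y).$ Comparing with \eqref{rep} and conditioning on $T,$ we obtain the inequality in \eqref{goal} with
\[
r(\eps,y)=\E\bigl[\eps\sqrt T\,d_T(y)\bigr]+\bigl({\rm tr}\,\Sigma(y)\bigr)^{1/2}\,W\bigl(\eps\sqrt T,\sqrt{T_0}\bigr).
\]
The variables $\eps^2T$ have mean one and converge in law to $T_0.$ Hence $r(\eps,y)\to0$ on $S.$ By Egorov's theorem we can choose $S_\eta$ on which $d_n\to0$ uniformly and both $\sup_nd_n$ and $\Sigma$ are bounded. On this set $r\to0$ uniformly.

Now let $\mu$ be ergodic, so that $a$ is constant. By Proposition \ref{fibreprop} and the Neumann series, $u_\eps(y)=\E_ye^{\ii\eps\theta\cdot X_T}$ is the first component of the solution $(u_\eps,v_\eps)$ to \eqref{fibre} with $\kappa=\eps\theta,$ $\lambda=\eps^2,$ $g=1.$ We have just shown that $u_\eps\to c:=(1+a\theta\cdot\theta)^{-1}$ boundedly almost everywhere. By the energy estimate, $v_\eps/\eps$ is bounded in $L^2_{\rm pot};$ let $v$ be a weak limit point.

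Dividing \eqref{fibre} by $\eps$ and passing to the limit shows that $A(v+\ii c\theta)$ is orthogonal to $L^2_{\rm pot},$ so $v=\ii cv_\theta.$ Taking $\varphi=1$ and dividing by $\eps^2$ gives $c\,A^{\rm hom}\theta\cdot\theta+c=1.$ Thus $a\theta\cdot\theta=A^{\rm hom}\theta\cdot\theta$ for all $\theta.$
\end{proof}

\begin{rmk}\label{traps}
{\rm There is no analogue of Theorem \ref{pde} in the $L^2$ operator norm. For $d\ge2,$ take balls $B_k\subset Q$ shrinking to a point, whose closed concentric doubles $2B_k\subset Q$ are disjoint. Let $d\mu$ be proportional to $\varrho\,dx,$ where $\varrho=\varrho_k>0$ on $2B_k\setminus B_k$ and $\varrho=1$ elsewhere in $Q.$ This measure is ergodic. If $\varrho_k\to0$ fast enough, cut-off functions of the balls give, for each $\eps,$ an orthonormal sequence $f_k$ supported in one cell with $\|\nabla f_k\|_{L^2(d\mu^\eps)}\to0.$ The corresponding solutions of \eqref{eq} satisfy $\|u_k^\eps-f_k\|_{L^2(d\mu^\eps)}\to0.$ So the resolvent is at distance at least one from every operator that is compact on functions supported in a cell.}
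\end{rmk}

\section{Proof of Theorem \ref{max}: estimates for weighted correctors}\label{proof}

In this section $C$ denotes constants that depend only on $K.$ We may assume that $\beta:=\|b\|_{-1}^2\in(0,\infty).$ By the Riesz theorem there is $F\in\mathcal V$ such that
\[
\langle b,g\rangle=\E[F\,\delta g]\quad\forall g\in L^2(m),\qquad2\,\E F^2=\beta.
\]
Define the energy density and the weight by
\[
\gamma(x)=\E[F^2\,|\,\xi_0=x]+\E[F^2\,|\,\xi_1=x],\qquad\nu=1+\gamma.
\]
Then $\int\gamma=\beta.$ Since $\delta g=0$ when $g(\xi_0)=g(\xi_1)=0,$ we have
\begin{equation}\label{supp}
|\langle b,g\rangle|^2\le2\,\cE(g)\int_{\{g\ne0\}}\gamma.
\end{equation}

For $j\ge0,$ let the corrector $h_j\in L^2(\nu\,dm)$ be the solution of
\begin{equation}\label{corr}
4^{-j}\nu h_j-Lh_j=b.
\end{equation}
It exists by the Lax--Milgram theorem, because $\cE$ is bounded and non-negative on $L^2(\nu\,dm).$

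\begin{prop}\label{sum}
There is $p\in[2,\infty),$ depending only on $K,$ such that
\[
\sum_{j\ge0}a_j\le C\beta,\qquad\text{where}\quad a_j:=\int\nu\,|2^{-j}h_j|^p.
\]
\end{prop}

\begin{rmk}
{\rm For a reversible chain one can take $p=2.$ Indeed, $-\nu^{-1}L$ is then self-adjoint in $L^2(\nu\,dm),$ and the spectral measure $\varsigma$ of $b/\nu$ satisfies $\int s^{-1}d\varsigma\le\beta.$ Hence $\sum_ja_j=\int\sum_j4^{-j}(4^{-j}+s)^{-2}d\varsigma(s)\le4\beta.$ A reader interested only in this case can go directly to Section \ref{concl}.}
\end{rmk}

\subsection{Summation over scales}

The adjoint $P^*$ is positive, preserves integrals and satisfies $P^*1=1.$ We use the seminorm
\[
[g]:=\int|L^*g|=2\int(-L^*g)_+,
\]
which vanishes on constants.

\begin{lem}\label{semi}
Let $f,g$ be bounded.

{\rm(i)} One has $[(g-c)_+]\le[g]$ and $[\min(g,c)]\le[g]$ for every $c\in\R.$

{\rm(ii)} If $f,g\ge0,$ and $f\le c$ on $\{g>0\},$ then $\cE(f,g)\le c[g]/2.$ In particular, $\cE(g)\le[g]/2$ when $0\le g\le1.$
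\end{lem}

\begin{proof}
We have $g_+-P^*g_+\le g_+-(P^*g)_+\le(g-P^*g)_+,$ so $[g_+]\le[g].$ This gives (i), as $\min(g,c)=c-(c-g)_+.$ For (ii), note that $\cE(f,g)=\langle f,-L^*g\rangle$ and that $-L^*g\le0$ on $\{g=0\}.$
\end{proof}

The next lemma is the only point of this section at which the sector condition is used. Put
\[
\rho=\frac{2+4K^2}{3+4K^2}\in\Bigl(\frac12,1\Bigr).
\]

\begin{lem}\label{angle}
If $\cE(f,g)\le c$ with $c\ge0,$ then $\cE(f+g)\le2\rho\bigl(\cE(f)+\cE(g)\bigr)+2c.$
\end{lem}

\begin{proof}
With $s=f+g$ and $t=f-g,$ one has
\[
4\cE(f,g)=\cE(s)-\cE(t)+\cE(t,s)-\cE(s,t)\ge\tfrac12\cE(s)-(1+2K^2)\cE(t).
\]
Thus $\cE(s)\le8c+(2+4K^2)\cE(t).$ It remains to substitute $\cE(t)=2\cE(f)+2\cE(g)-\cE(s).$
\end{proof}

\begin{lem}\label{stack}
Let $g_0,\dots,g_N$ be bounded non-negative functions, and let $\Lambda>0$ satisfy
\[
\sum_{j=0}^N\Bigl(4^j[g_j]+\int\nu g_j\Bigr)\le\Lambda.
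\]
Put $u_j=\min((g_j-1)_+,1)$ and $U=\sum_j2^ju_j.$ There is $\sigma_0\in(0,1/4),$ depending only on $K,$ such that
\[
|\langle b,U\rangle|\le C\beta^\sigma\Lambda^{1-\sigma}\qquad\forall\sigma\in(0,\sigma_0].
\]
\end{lem}

\begin{proof}
We stack the functions in order of decreasing $j$ and cut the stack into layers. Set
\[
v_j=\min(g_j,1),\qquad V_j=\sum_{i>j}v_i,\qquad V=\sum_iv_i,\qquad I_j(x)=\bigl(V_j(x),\,V_j(x)+u_j(x)\bigr).
\]
Note that $v_j=1$ wherever $u_j>0.$ Hence the intervals $I_j(x)$ lie in $(0,V(x)),$ and $I_i(x)\subset(0,V_j(x))$ for $i>j.$ Moreover, the left endpoints of the non-empty intervals are at distance at least one from each other. For $0\le s\le t$ put
\[
u_j^{s,t}(x)=\bigl|I_j(x)\cap(s,t)\bigr|,\qquad U^{s,t}=\sum_j2^ju_j^{s,t}.
\]
These functions are additive in the interval $(s,t),$ and $U^{0,t}=U$ for $t\ge N+1.$

{\it Step 1: adjacent layers.} We have $u_j^{s,t}=\Phi(V_j+u_j)-\Phi(V_j),$ where $\Phi(z)=\min((z-s)_+,t-s).$ Lemma \ref{semi}(i) gives $[u_j^{s,t}]\le[g_j]+2\sum_{i>j}[g_i],$ and so $\sum_j4^j[u_j^{s,t}]\le2\Lambda.$

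Let $s\le t\le t'.$ If $u_j^{s,t}(x)>0,$ then $V_j(x)<t,$ so $u_i^{t,t'}(x)=0$ for all $i>j.$ Hence $U^{t,t'}(x)\le2^{j+1}$ at such points. By Lemma \ref{semi}(ii),
\begin{equation}\label{tri}
\cE\bigl(U^{t,t'},U^{s,t}\bigr)\le\sum_j4^j[u_j^{s,t}]\le2\Lambda.
\end{equation}

{\it Step 2: layers of a given thickness.} Fix an integer $B\ge1.$ Write $u_{j,l}$ and $U_l$ for the functions that correspond to the interval $(lB,(l+1)B),$ $l\ge0.$ For given $x$ and $l,$ at most $B+1\le2B$ of the numbers $u_{j,l}(x)$ are non-zero. Applying this at $\xi_0$ and $\xi_1$ gives
\[
(\delta U_l)^2\le4B\sum_j4^j(\delta u_{j,l})^2.
\]
The sum $\sum_l|\delta u_{j,l}|$ does not exceed the length of the symmetric difference of $I_j(\xi_0)$ and $I_j(\xi_1),$ which is at most $2|\delta V_j|+|\delta u_j|.$

By Lemma \ref{semi}, both $\sum_j4^j\cE(u_j)$ and $\sum_j4^j\cE(v_j)$ are at most $\Lambda/2.$ Since
\[
2^j\cE(V_j)^{1/2}\le\sum_{i>j}2^{j-i}\,2^i\cE(v_i)^{1/2},
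\]
Young's convolution inequality gives $\sum_j4^j\cE(V_j)\le\Lambda/2$ as well. Therefore
\begin{equation}\label{blocks}
\sum_l\cE(U_l)\le4B\sum_j4^j\bigl(8\cE(V_j)+2\cE(u_j)\bigr)\le20B\Lambda.
\end{equation}

{\it Step 3: merging the layers.} Let $k\ge0.$ Divide $(0,8^k)$ into $2^k$ intervals of length $B=4^k,$ and merge neighbours in pairs, $k$ times. By \eqref{tri} and Lemma \ref{angle}, each round multiplies the sum of the energies by at most $2\rho$ and adds at most $4\cdot2^k\Lambda.$ Starting from \eqref{blocks} and using $1/2<\rho<1,$ we obtain
\begin{equation}\label{gain}
\cE\bigl(U^{0,8^k}\bigr)\le20(2\rho)^k4^k\Lambda+4\cdot4^k\Lambda\le24(8\rho)^k\Lambda.
\end{equation}

{\it Step 4: pairing with $b.$} We have $\int\gamma V\le\Lambda.$ The function $U^{8^i,8^{i+1}}$ vanishes outside $\{V>8^i\},$ and the integral of $\gamma$ over this set is at most $8^{-i}\Lambda.$ By \eqref{supp} and \eqref{gain},
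\[
\bigl|\bigl\langle b,U^{8^i,8^{i+1}}\bigr\rangle\bigr|\le C\rho^{i/2}\Lambda.
\]
The function $U^{0,8^k}$ vanishes outside $\{V\ge1\}.$ The integral of $\gamma$ over this set is at most $q\Lambda,$ where $q=\min(1,\beta/\Lambda).$ Summing over $i\ge k,$ we find
\[
|\langle b,U\rangle|\le C\Lambda\bigl((8^kq)^{1/2}+\rho^{k/2}\bigr)\qquad\forall k\ge0.
\]
Choose $k$ with $64^k\le q^{-1}<64^{k+1},$ and put $\sigma_0=\log(1/\rho)/(2\log64).$ The first term in brackets is at most $q^{1/4},$ and the second is at most $\sqrt2\,q^{\sigma_0}.$ Both are bounded by $\sqrt2\,(\beta/\Lambda)^\sigma$ for $0<\sigma\le\sigma_0.$
\end{proof}

\begin{proof}[Proof of Proposition \ref{sum}]
Fix $\eta>0$ and $N.$ Put $\Omega_j=\{h_j>2^j\eta\}$ and $\Lambda=\sum_{j\le N}\int_{\Omega_j}\nu<\infty.$ Let $w_j\in L^2(\nu\,dm)$ solve the adjoint problem
\[
4^{-j}\nu w_j-L^*w_j=4^{-j}\nu\mathbf 1_{\Omega_j}.
\]
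For every $g$ one has $\langle g_+,-L^*g\rangle\ge\cE(g_+)\ge0.$ Applying this to $g=w_j-1$ and $g=-w_j$ shows that $0\le w_j\le1.$ Integrating the equation gives $\int\nu w_j=\int_{\Omega_j}\nu,$ and hence $4^j[w_j]\le2\int_{\Omega_j}\nu.$ By duality with \eqref{corr},
\[
\langle b,2^jw_j\rangle=2^{-j}\int_{\Omega_j}\nu h_j\ge\eta\int_{\Omega_j}\nu.
\]

Next, decompose $w_j$ by amplitude into the uniformly convergent series
\[
w_j=\sum_{i\ge1}2^{-i}\min\bigl((2^iw_j-1)_+,1\bigr).
\]
If $\Lambda>0,$ then for each $i$ Lemma \ref{stack} applies to $g_j=2^iw_j,$ with $3\cdot2^i\Lambda$ in place of $\Lambda.$ It follows that
\[
\eta\Lambda\le C\sum_{i\ge1}2^{-i}\beta^\sigma(2^i\Lambda)^{1-\sigma}=\frac C{2^\sigma-1}\,\beta^\sigma\Lambda^{1-\sigma}.
\]
We solve for $\Lambda,$ let $N\to\infty,$ and repeat the argument for $-b.$ The result is
\[
\sum_{j\ge0}\int_{\{|h_j|>2^j\eta\}}\nu\le C(K,\sigma)\,\beta\,\eta^{-1/\sigma}\qquad\forall\eta>0,\quad\sigma\in(0,\sigma_0].
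\]
Take $p=1+1/\sigma_0.$ Multiply by $p\eta^{p-1}$ and integrate in $\eta,$ using $1/\sigma=p-1$ for $\eta\le1$ and $1/\sigma=p+1$ for $\eta>1.$ This proves the claim.
\end{proof}

\subsection{Conclusion of proof: the chain started from an arbitrary set}\label{concl}

We write $\PP_\Omega,$ $\E_\Omega$ for the stationary law conditioned on $\xi_0\in\Omega.$

\begin{prop}\label{key}
Let $n=4^j,$ and let $\Omega\subset\{\gamma^*\le1\}$ be a set of positive measure with $m(\Omega)\ge a_j.$ Then
\[
\E_\Omega\max_{k\le n}|S_k(b)|\le C_0\sqrt n,
\]
where $C_0$ depends only on $K.$
\end{prop}

\begin{proof}
Write $h=h_j,$ $\lambda=1/n,$ $\alpha=2/p\in(0,1]$ and $\Gamma(x)=\E_x(\delta h)^2.$ For a stopping time $\tau\le n,$ define the occupation density $w$ by
\[
\int w\phi=\lambda\,m(\Omega)\,\E_\Omega\sum_{k<\tau}\phi(\xi_k).
\]
By stationarity $0\le w\le1.$ Since $\gamma^*\le1$ on $\Omega,$ we have $\int w\gamma\le m(\Omega)$ and $\int w\nu\le2m(\Omega).$ H\"older's inequality gives
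\begin{equation}\label{hold}
\lambda\int\nu h^2w\le\lambda\int\nu h^2w^{1-\alpha}\le a_j^\alpha\Bigl(\int\nu w\Bigr)^{1-\alpha}\le2m(\Omega).
\end{equation}
Optional stopping yields
\begin{equation}\label{dyn}
\int wL\phi=\lambda\,m(\Omega)\,\E_\Omega\bigl[\phi(\xi_\tau)-\phi(\xi_0)\bigr]\qquad\forall\phi\in L^1(m).
\end{equation}

{\it Step 1: the energy of $w.$} Put $w_i=w(\xi_i),$ $i=0,1.$ With $\phi=w^\alpha,$ formula \eqref{dyn} gives $\E[w_0(w_0^\alpha-w_1^\alpha)]\le\lambda m(\Omega).$ Let $\Psi(t)=t^{1+\alpha}/(1+\alpha).$ As $w_0$ and $w_1$ have the same law, the left-hand side equals
\[
\E\bigl[\Psi(w_0)-\Psi(w_1)-\Psi'(w_1)(w_0-w_1)\bigr].
\]
Let $\xi_+$ be whichever of $\xi_0,\xi_1$ has the larger value of $w,$ with $\xi_+=\xi_0$ in a tie. Since $\Psi''(t)=\alpha t^{\alpha-1}$ is non-increasing, Taylor's formula gives
\begin{equation}\label{wen}
\E\bigl[(\delta w)^2w(\xi_+)^{\alpha-1}\bigr]\le p\lambda\,m(\Omega),
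\end{equation}
where the integrand is taken to be zero if $w(\xi_+)=0.$

{\it Step 2: the source term.} We use the product rule in the form
\[
\delta(wh)=\min(w_0,w_1)\,\delta h+h(\xi_+)\,\delta w.
\]
The definition of $\gamma$ gives $\E[F^2w_0]\le\int w\gamma$ and $\E[F^2(h^2w^{1-\alpha})(\xi_+)]\le\int\gamma h^2w^{1-\alpha}.$ By the Cauchy--Schwarz inequality, \eqref{wen} and \eqref{hold},
\begin{equation}\label{source}
\begin{aligned}
|\langle b,wh\rangle|=\bigl|\E[F\,\delta(wh)]\bigr|&\le\Bigl(\int w\gamma\int w\Gamma\Bigr)^{1/2}+\Bigl(p\lambda\,m(\Omega)\int\gamma h^2w^{1-\alpha}\Bigr)^{1/2}\\
&\le\Bigl(m(\Omega)\int w\Gamma\Bigr)^{1/2}+\sqrt{2p}\;m(\Omega).
\end{aligned}
\end{equation}
The last step uses $\gamma\le\nu,$ and is the reason for the weight in \eqref{corr}.

{\it Step 3: the energy of $h.$} Introduce the finite quantities
\[
H_\tau=\lambda\,\E_\Omega h(\xi_\tau)^2,\qquad J_\tau=\lambda\,\E_\Omega\sum_{k<\tau}\Gamma(\xi_k)=\frac1{m(\Omega)}\int w\Gamma.
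\]
For a deterministic time $k,$ Jensen's inequality and stationarity give $H_k^{p/2}\le a_j/m(\Omega)\le1.$ By \eqref{corr},
\[
L(h^2)=\Gamma+2hLh=\Gamma+2\lambda\nu h^2-2hb.
\]
Insert $\phi=h^2$ into \eqref{dyn}, and use \eqref{hold}, \eqref{source} and $H_0\le1.$ This gives
\begin{equation}\label{HJ}
|H_\tau-J_\tau|\le5+2\sqrt{2p}+2J_\tau^{1/2}.
\end{equation}
For $\tau=n$ we know that $H_n\le1,$ and so $J_n\le C.$ For general $\tau$ we have $J_\tau\le J_n,$ and so \eqref{HJ} gives $H_\tau\le C.$

Now let $\tau$ be the first $k\le n$ with $|h(\xi_k)|>t\sqrt n,$ or $\tau=n$ if there is none. We obtain $\PP_\Omega(\max_{k\le n}|h(\xi_k)|>t\sqrt n)\le Ct^{-2}$ for all $t>0.$ Hence
\begin{equation}\label{hmax}
\E_\Omega\max_{0\le k\le n}|h(\xi_k)|\le C\sqrt n.
\end{equation}

{\it Step 4: the sums $S_k(b).$} By \eqref{corr},
\[
S_k(b)=h(\xi_0)-h(\xi_k)+N_k+\lambda\sum_{i<k}(\nu h)(\xi_i),\qquad N_k=\sum_{i=1}^k\bigl(h(\xi_i)-Ph(\xi_{i-1})\bigr).
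\]
The first two terms are controlled by \eqref{hmax}. The martingale $N_k$ satisfies $\E_\Omega N_n^2\le nJ_n\le Cn,$ so Doob's inequality applies to it. For the last term, take $w$ corresponding to $\tau=n.$ By \eqref{hold},
\[
\lambda\,\E_\Omega\sum_{i<n}(\nu|h|)(\xi_i)=\frac1{m(\Omega)}\int w\nu|h|\le\frac1{m(\Omega)}\Bigl(\int w\nu\int w\nu h^2\Bigr)^{1/2}\le2\sqrt n.\qedhere
\]
\end{proof}

Consider the sets
\[
B_j=\Bigl\{x:\ \gamma^*(x)\le1,\ \ \E_x\max_{k\le4^j}|S_k(b)|>C_02^j\Bigr\}.
\]
Proposition \ref{key} shows that $m(B_j)\le a_j,$ since otherwise it could be applied with $\Omega=B_j.$ Outside $\{\gamma^*>1\}$ and all the sets $B_j,$ one has $\mathcal Mb\le2C_0.$ By \eqref{hopf} and Proposition \ref{sum},
\[
m\{\mathcal Mb>2C_0\}\le\beta+\sum_ja_j\le C\|b\|_{-1}^2.
\]
Applying this bound to $2C_0b/t$ completes the proof of Theorem \ref{max}.

\section{The magnetic field, additive functionals and random conductances}\label{appl}

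Consider first the Maxwell system in the form studied in \cite{CD2}, on a cylindrical structure $\mu\times dx_3,$ where $\mu$ is any periodic measure on $\R^2.$ Suppose that the inverse permittivity $\mathsf A$ does not depend on $x_3$ and is block diagonal, with an upper $2\times2$ block $\mathsf A'$ satisfying \eqref{ell}. For polarised fields $H^\eps=(0,0,u^\eps(x_1,x_2)),$ the system
\[
\curl\bigl(\mathsf A(\cdot/\eps)\curl H^\eps\bigr)+H^\eps=(0,0,f)
\]
is posed weakly on the cross-section, with test fields of the same polarisation. One has $\curl H^\eps=(\mathsf J\nabla u^\eps,0),$ where $\mathsf J$ is the rotation by $-\pi/2.$ The system is therefore equation \eqref{eq} with $A=\mathsf J^\top\mathsf A'\mathsf J,$ and Theorem \ref{pde} gives the following.

\begin{cor}
For every periodic cross-section $\mu,$ the polarised magnetic field satisfies \eqref{goal}.
\end{cor}

The next statement answers the question of \cite{KV}, which concerns the reversible case, and covers also the setting of \cite{V}.

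\begin{cor}
{\rm(i)} Let a stationary chain satisfy the sector condition, and let $b\in L^2(m),$ $\|b\|_{-1}<\infty.$ Then for almost every $x$ the process $n^{-1/2}S_{\lfloor nt\rfloor}(b)$ converges in law under $\PP_x$ to a Brownian motion.

{\rm(ii)} Let $\zeta_t$ be a Markov process with c\`adl\`ag paths in a Polish space, invariant law $m$ and generator $\mathcal L$ in $L^2(m).$ Let $V\in L^2(m),$ and suppose that on the domain of $\mathcal L$
\[
|\langle\mathcal Lf,g\rangle|\le K\langle-\mathcal Lf,f\rangle^{1/2}\langle-\mathcal Lg,g\rangle^{1/2},\qquad|\langle V,g\rangle|\le C\langle-\mathcal Lg,g\rangle^{1/2}.
\]
Then the same conclusion holds for $n^{-1/2}\int_0^{nt}V(\zeta_s)\,ds.$
\end{cor}

\begin{proof}
For (i), apply Theorem \ref{qip} with $Z_k=b(\xi_{k-1}).$

For (ii), let $T_0=0<T_1<\dots$ be the points of an independent Poisson process of unit rate. Put $\xi_k=\zeta_{T_k}$ and $Z_k=\int_{T_{k-1}}^{T_k}V(\zeta_s)\,ds.$ Then $P=(I-\mathcal L)^{-1},$ and the drift is $PV.$ With $u=Pg$ and $u'=Pg',$ we have, as in \eqref{yos},
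\[
\cE(g,g')=\langle-\mathcal Lu,u'\rangle+\langle g-u,g'-u'\rangle,\qquad\langle PV,g\rangle=\langle V,u\rangle+\langle V,g-u\rangle-\cE(V,g).
\]
The first identity gives the sector condition, and then the second gives $\|PV\|_{-1}<\infty.$ The variables $\int_{T_{k-1}}^{T_k}|V(\zeta_s)|\,ds$ are stationary and square integrable. Hence Assumption \ref{ass} holds, and by the Borel--Cantelli lemma their maximum over $k\le n$ is almost surely $o(\sqrt n).$ Since $T_k/k\to1,$ the claim follows from Theorem \ref{qip}.
\end{proof}

Finally, let $\omega_{xy}=\omega_{yx}\ge0,$ for distinct $x,y\in\Z^d,$ be random conductances whose law $\mathbf P$ is stationary and ergodic under the shifts $\tau_x.$ Suppose that $\omega_{xy}>0$ for nearest neighbours. The associated walk $X_n$ starts at the origin and jumps from $x$ to $y$ with probability proportional to $\omega_{xy}.$

\begin{cor}
Let $d\ge1$ and $\mathbf E\sum_x\omega_{0x}|x|^2<\infty.$ Then for $\mathbf P$-almost every $\omega$ the process $n^{-1/2}X_{\lfloor nt\rfloor}$ converges in law to a Brownian motion with a deterministic covariance $\Sigma.$ If also $\mathbf E\,\omega_{0e}^{-1}<\infty$ for the coordinate vectors $e,$ then $\Sigma$ is positive definite.
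\end{cor}

\begin{proof}
Put $\xi_n=\tau_{X_n}\omega$ and $Z_n=X_n-X_{n-1},$ and let $m$ be the probability measure proportional to $\sum_x\omega_{0x}\,d\mathbf P.$ By stationarity and symmetry, $(\xi_0,Z_1,\xi_1)$ has the same law as $(\xi_1,-Z_1,\xi_0).$ So the chain is reversible, and $\E[Z_1g(\xi_0)]=-\frac12\E[Z_1\delta g].$ Since $\E|Z_1|^2<\infty,$ Assumption \ref{ass} holds. If $\cE(g)=0,$ then $g$ is shift invariant and hence constant. Theorem \ref{qip} now gives the first claim.

Suppose that $\Sigma\theta\cdot\theta=0.$ By \eqref{mart}, $\theta\cdot G(\omega,\tau_e\omega)=-\theta\cdot e$ almost surely. Each component of $G(\omega,\tau_e\omega)$ is a limit in $L^2(\omega_{0e}\,d\mathbf P)$ of functions $g_l(\tau_e\omega)-g_l(\omega),$ which have $\mathbf P$-mean zero. When $\mathbf E\,\omega_{0e}^{-1}<\infty,$ the convergence also holds in $L^1(\mathbf P).$ Hence $\theta\cdot e=0$ for all $e.$
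\end{proof}

\section{Further developments of the method}

{\bf 1.} The proof depends on the positivity of the Green kernel. It does not cover the unpolarised Maxwell system or elasticity, and we do not know whether \eqref{goal} has an analogue for these systems on an arbitrary measure.

\noindent{\bf 2.} The proof of Proposition \ref{key} applies to every stationary chain and every finite $p\ge2,$ with $C_0$ depending on $p.$ Thus the maximal inequality holds whenever Proposition \ref{sum} does. It would be of interest to establish the latter for time-dependent conductances and for incompressible drifts with unbounded stream matrices, where the sector condition may fail.

\end{document}
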